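\documentclass[12pt,letterpaper,reqno,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\el}{\mathbb L}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
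\newcommand{\sQ}{\mathcal Q}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\EN}{\mathcal E}
\newcommand{\sinf}{\mathcal S^\infty}
\newcommand{\bmo}{\mathrm{bmo}}
\newcommand{\EBMO}{\mathrm{EBMO}}
\newcommand{\bW}{\boldsymbol W}
\newcommand{\aE}{\boldsymbol E}
\newcommand{\af}{\boldsymbol f}
\newcommand{\one}{\mathbf 1}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\hQ}{\hat{\QQ}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\define}[1]{\textbf{#1}}

\title{Incomplete stochastic equilibria without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kardaras, Xing and \v Zitkovi\'c proved that an incomplete Brownian market populated by agents with dynamic monetary utilities has a unique Radner equilibrium if the random endowments are small. We show that an equilibrium exists when the smallness assumption is dropped and nothing is put in its place. Uniqueness does not survive: two exponential agents with two-valued endowments can have a continuum of equilibria. It does hold for generic bounded endowments. Existence follows from a compactness principle for adapted processes, which solves non-Markovian systems of quadratic BSDEs under an a-priori boundedness condition alone.
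\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The equilibrium problem}
Finitely many agents, each with a dynamic monetary utility and a random endowment paid at time $T$, observe two independent Brownian motions $B$ and $W$. They can trade the risk in $B$, but not the risk in $W$. A Radner equilibrium is a market price of risk at which their optimal positions add up to zero. This is a Brownian version of the ``fast-and-slow'' model of \cite{Zit12}.

Kardaras, Xing and \v Zitkovi\'c \cite{KXZ} reduced the problem to a fully coupled system of quadratic backward stochastic differential equations (BSDEs). Their main result, \cite[Theorem 3.6]{KXZ}, gives exactly one equilibrium when all endowments are sufficiently small in an entropic BMO seminorm. We determine whether each of its two conclusions, existence and uniqueness, remains true for endowments of arbitrary size.

\subsection*{Earlier work}
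For exponential utilities, equilibria are known to exist close to a Pareto optimal allocation \cite{KXZ22}. They also exist when the endowments are sufficiently regular functions of the terminal value of a diffusion. This was proved for short horizons in \cite{CL15}, and for all horizons in \cite[Theorem 3.1]{XZ18}. Global results for related Markovian models are in \cite{WZ20,ESX22}, and a model with limited participation is solved in \cite{Wes}. To our knowledge, existence for large non-Markovian endowments in the model of \cite{KXZ} has been open even for two exponential agents with bounded endowments.

The obstacle lies in the theory of quadratic systems. Such a system may have no solution \cite{FdR11}. The general non-Markovian existence theorems ask for small data or weak coupling \cite{Tev08,HR19,HSZ26}, or for a diagonal, triangular or similarly special driver \cite{HT16,JZ22,Jac23,FHT25,FHT26}.

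The work closest to ours in its conclusions is that of Wang \cite{Wang26}. For a two-parameter family of systems of two equations, driven by one Brownian motion and arising from a two-player game, it proves existence for all bounded terminal values, non-uniqueness for some, and uniqueness for generic ones. The existence proof there uses coordinates in which both components are martingales under a common measure. The equilibrium system does not belong to that family.

\subsection*{Our results}
We prove three statements about equilibria.
\begin{enumerate}
\item Under the standing assumptions of \cite{KXZ}, an equilibrium always exists (Theorem \ref{thm:main}). The horizon and the number of agents are arbitrary, the preferences may be random, and the endowments may be large, unbounded and path dependent.
\item Uniqueness can fail. There is an economy with two identical exponential utilities and two-valued endowments which has a continuum of equilibria (Theorem \ref{thm:many}).
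\item For every risk profile, the equilibrium is unique and stable for a dense $G_\delta$ set of bounded endowments. Any bounded endowment can be brought into this set by a change on an event of arbitrarily small probability (Theorem \ref{thm:generic}).
\end{enumerate}
The first statement is a consequence of Theorem \ref{thm:bsde}. That theorem shows that, for a continuous driver of quadratic growth, the a-priori boundedness condition (AB) of \cite{XZ18} is by itself sufficient for existence.

\subsection*{Compactness in place of contraction}
Bounds on approximate solutions of the equilibrium system are easy to obtain. The difficulty is that bounded sets of random variables are not relatively compact for convergence in probability, while weak limits do not pass through the driver.

We therefore let the level of approximation be a predictable process, rather than a number. Two of the resulting approximate solutions can be pasted, from time $t$ on, along any event in $\sF_t$, and the result can be solved backwards to time $0$. Theorem \ref{thm:compact} shows that decreasing sequences of bounded sets with this pasting property have a common limit point. Its proof combines the measurable subsequences of \cite{KS01} with a minimality argument and the classical Mittag-Leffler construction for inverse limits.

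\subsection*{Some notational conventions}
Fix $T>0$, and let $(\sF_t)_{t\in[0,T]}$ be the augmented filtration of a $d'$-dimensional Brownian motion $\bW$ on $(\Omega,\sF_T,\PP)$. The dimension $d'$ is arbitrary in Section \ref{sec:bsde} and in the proofs of its results. Elsewhere $d'=2$ and $\bW=(B,W)$. We identify random variables that agree a.s., and integrands that agree $dt\otimes d\PP$-a.e. The Euclidean norm of a vector or a matrix is $|\cdot|$, and $\EE_\tau=\EE[\,\cdot\,|\sF_\tau]$.

The space $\sinf$ consists of bounded continuous adapted processes, and $\sP^2$ of predictable $\zeta$ with $\int_0^T|\zeta_t|^2dt<\infty$ a.s. We write $\zeta\in H^2$ if this integral has finite mean, and $\zeta\in\bmo$ if
\[
\norm{\zeta}_{\bmo}^2=\sup_\tau\Big\|\EE_\tau\int_\tau^T|\zeta_t|^2dt\Big\|_{\el^\infty}<\infty,
\]
where $\tau$ ranges over the $[0,T]$-valued stopping times. The same quantity computed under $\QQ$ defines $\norm{\zeta}_{\bmo(\QQ)}$. Stochastic integrals and exponentials are written $\zeta\cdot\bW$ and $\EN(\cdot)$.

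We use two standard facts from \cite[Chapters 2 and 3]{Kaz94}.
\begin{enumerate}
\item[(K1)] For $\zeta\in\bmo$ and $k\in\N$, we have $\EE[(\int_0^T|\zeta_t|^2dt)^k]\le k!\,\norm{\zeta}_{\bmo}^{2k}$.
\item[(K2)] For $b\in\bmo$, the variable $\EN(b\cdot\bW)_T$ is the density of a probability $\QQ\sim\PP$, and lies in $\el^p$ for some $p>1$. Moreover, $\norm{\zeta}_{\bmo(\QQ)}\le C\norm{\zeta}_{\bmo}$, where $C$ depends only on an upper bound for $\norm b_{\bmo}$.
\end{enumerate}
The constant $C$ may change from line to line. All proofs are in Section \ref{sec:proofs}.

\section{Systems of quadratic BSDEs}\label{sec:bsde}

\subsection{Backward-stable sets}
Let $\DD=\{kT2^{-n}:n\in\N,\ k=0,\dots,2^n\}$, and fix a closed ball in $\R^d$. For $S\subseteq\DD$, let $\sY_S$ be the set of families $y=(y_t)_{t\in S}$ in which each $y_t$ is an $\sF_t$-measurable random variable with values in that ball. We give $\sY_S$ the topology of convergence in probability (equivalently, in $\el^1$) at each $t\in S$. It is completely metrizable. It is also separable, because $\sF_T$ is countably generated up to null sets.

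\begin{defn}[Backward stability]
A set $\sC\subseteq\sY_S$ is \define{backward stable} if, for all $y,y'\in\sC$, $t\in S$ and $A\in\sF_t$, there exists $y''\in\sC$ such that
\[
y''_s=\one_Ay_s+\one_{A^c}y'_s\qquad\text{for all }s\in S\text{ with }s\ge t.
\]
\end{defn}

The values of $y''$ before $t$ need not be related to those of $y$ and $y'$.

\begin{thm}[Compactness principle]\label{thm:compact}
If $\sC_1\supseteq\sC_2\supseteq\cdots$ are nonempty backward-stable subsets of $\sY_{\DD}$, then $\bigcap_n\overline{\sC_n}\ne\emptyset$.
\end{thm}

\subsection{Existence under a-priori boundedness}
Consider the system
\begin{equation}\label{eq:bsde}
dY_t=-F_t(Y_t,Z_t)\,dt+Z_t\,d\bW_t,\qquad Y_T=\xi.
\end{equation}
A \define{solution} consists of a continuous adapted $\R^d$-valued process $Y$ and an $\R^{d\times d'}$-valued process $Z\in\sP^2$. It is a \define{bmo-solution} if $Z\in\bmo$.

Vectors $a_1,\dots,a_m$ \define{positively span} $\R^d$ if $\max_ka_k^\top y>0$ for every $y\neq0$. They then span $\R^d$ linearly and, by compactness of the unit sphere,
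\begin{equation}\label{eq:span}
|y|\le C\max_ka_k^\top y,\qquad y\in\R^d.
\end{equation}

\begin{ass}\label{ass:AB}
The random field $F$ is predictable for each $(y,z)$, and continuous in $(y,z)$ for each $(\omega,t)$. There are vectors $a_1,\dots,a_m$ which positively span $\R^d$, constants $K,\gamma_k\ge0$, a nonnegative process $\beta\in\bmo$, and predictable processes $0\le\ell^k\le\beta^2$, such that
\begin{enumerate}
\item $|F_t(y,z)|\le\beta_t^2+K|z|^2$;
\item $a_k^\top F_t(y,z)\le\ell^k_t+\beta_t|a_k^\top z|+\frac{\gamma_k}2|a_k^\top z|^2$ for each $k$;
\item for each $k$, either $\gamma_k=0$ or $\int_0^T\ell^k_t\,dt\in\el^\infty$.
\end{enumerate}
\end{ass}

\begin{thm}[Global existence]\label{thm:bsde}
Under Assumption \ref{ass:AB}, the system \eqref{eq:bsde} has a solution $(Y,Z)\in\sinf\times\bmo$ for every bounded $\sF_T$-measurable $\xi$.
\end{thm}

\begin{rem}\
\begin{enumerate}
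\item Condition (AB) of \cite{XZ18} is the inequality in (2) with a deterministic integrable $\ell^k$ and no linear term. There, and in \cite{JZ22,FHT25}, it is used together with further structural conditions on the driver. The extra terms allowed here accommodate unbounded endowments.
\item Every bounded predictable driver which is continuous in $(y,z)$ satisfies Assumption \ref{ass:AB}. Theorem \ref{thm:bsde} thus contains a Peano-type theorem for systems. In contrast to the weak solutions of \cite{BR14}, the solution is adapted to the given Brownian filtration.
\item The theorem also gives the existence part of \cite[Theorem 1.1]{Wang26} when $\alpha_1\alpha_2\neq0$. The driver there is $F^i(z)=z_i(z_1+z_2)-\frac12\alpha_iz_i^2$. For $a=(u,v)$, the quadratic form $a^\top F$ is negative definite on $\{a^\top z=0\}$, and so satisfies (2), whenever $uv(\alpha_1v+\alpha_2u)>0$. This inequality holds on three alternating sectors of the plane. Any three vectors, one from each sector, positively span $\R^2$.
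\end{enumerate}
\end{rem}

\section{Monetary utilities and the single-agent problem}

This section recalls the model and the single-agent theory of \cite{KXZ}. We include short proofs to keep the paper self-contained.

\subsection{Monetary utilities}
Let $\sQ$ be the set of probabilities $\QQ\sim\PP$ whose density lies in $\el^p$ for some $p>1$. For $\QQ\in\sQ$, define $\theta(\QQ)\in\sP^2$ by $d\QQ/d\PP=\EN(-\theta(\QQ)\cdot\bW)_T$. The relative entropy $H(\QQ|\PP)=\frac12\EE^\QQ\int_0^T|\theta_t(\QQ)|^2dt$ is then finite.

\begin{ass}\label{ass:f}
The \define{penalty function} $f:\Omega\times[0,T]\times\R^2\to\R_+$ is predictable for each $(p,q)\in\R^2$. For each $(\omega,t)$ it is $C^2$ in $(p,q)$, with $f_t(0)=0$ and $Df_t(0)=0$. The eigenvalues of $D^2f$ lie in $[\delta,\Delta]$, for some constants $0<\delta\le\Delta$.
\end{ass}

The associated \define{monetary utility} is
\[
U(G)=\inf_{\QQ\in\sQ}\EE^\QQ\Big[G+\int_0^Tf_t(\theta_t(\QQ))\,dt\Big],
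\]
where an expectation is $+\infty$ if the positive part is not integrable. The choice $f(p,q)=\frac\delta2(p^2+q^2)$ gives the exponential certainty equivalent $-\delta\log\EE[e^{-G/\delta}]$.

We shall work with the partial conjugate
\[
h_t(p,\nu)=\sup_{q\in\R}\big(q\nu-f_t(p,q)\big).
\]

\begin{lem}[{cf.\ \cite[Lemma 2.2]{KXZ}}]\label{lem:h}
Under Assumption \ref{ass:f}, the following hold.
\begin{enumerate}
\item $h_t$ is $C^2$, $h_t(0)=0$, $Dh_t(0)=0$, $D^2h$ is uniformly bounded, and $\partial_{11}h\le-\delta$.
\item The supremum is attained at $q=\partial_2h_t(p,\nu)$, and there $Df_t(p,q)=(-\partial_1h_t(p,\nu),\nu)$.
\item $h_t(p,\nu)\ge-\frac\Delta2p^2$ and $h_t(p,\nu)+p\mu\le\frac1{2\delta}(\mu^2+\nu^2)$ for all $p,\mu,\nu\in\R$.
\end{enumerate}
\end{lem}

\subsection{The market and the agent's problem}
Given a \define{market price of risk} $\ld\in\bmo$, the traded asset is $B^\ld=B+\int_0^\cdot\ld_t\,dt$, and the interest rate is zero. Let $\sM^\ld$ be the set of $\QQ\in\sQ$ under which $B^\ld$ is a local martingale. The set $\sA^\ld$ of \define{admissible strategies} consists of those $\pi\in\sP^2$ for which $\pi\cdot B^\ld$ is a supermartingale under every $\QQ\in\sM^\ld$. An agent with endowment $E$ maximizes $U(E+\pi\cdot B^\ld_T)$ over $\pi\in\sA^\ld$.

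We write $E/\delta\in\EBMO$ (\define{entropic BMO}) if $E=X_T$ for a continuous adapted process $X$ with
\begin{equation}\label{eq:X}
dX_t=\tfrac1{2\delta}|\zeta_t|^2dt+\zeta_t\,d\bW_t,\qquad\zeta\in\bmo.
\end{equation}
In that case $\norm E_{\EBMO,\delta}=\norm\zeta_{\bmo}$. Every bounded $E$ qualifies, with $X_t=-\delta\log\EE_t[e^{-E/\delta}]$. By (K1), \eqref{eq:X} implies that $E$ has moments of all orders, so the moment condition imposed on $E_+$ in \cite{KXZ} is automatic.

\begin{prop}[{cf.\ \cite[Propositions 2.3 and 2.4]{KXZ}}]\label{prop:single}
Let $f$ satisfy Assumption \ref{ass:f}, and let $\ld\in\bmo$ and $E/\delta\in\EBMO$. Then
\begin{equation}\label{eq:single}
dY_t=\big(h_t(\ld_t,\nu_t)+\ld_t\mu_t\big)dt+\mu_t\,dB_t+\nu_t\,dW_t,\qquad Y_T=E,
\end{equation}
has a bmo-solution. For any such solution, $Y_0$ is the agent's maximal utility, and
\[
\hat\pi=-\partial_1h(\ld,\nu)-\mu
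\]
is the unique optimal strategy.
\end{prop}

\section{Equilibrium}

\subsection{Equilibria and their BSDE characterization}
There are $I\in\N$ agents, with endowments $\aE=(E^i)_i$ and \define{risk profile} $\af=(f^i)_i$. The following is \cite[Assumption 3.1]{KXZ}.

\begin{ass}\label{ass:eq}
Each $f^i$ satisfies Assumption \ref{ass:f} with constants $\delta_i\le\Delta_i$, and $E^i/\delta_i\in\EBMO$.
\end{ass}

\begin{defn}[Equilibrium]
A process $\ld\in\bmo$ is an \define{equilibrium} if the agents have optimal strategies $\pi^i\in\sA^\ld$ with $\sum_i\pi^i=0$. We write $\Lambda(\aE,\af)$ for the set of equilibria.
\end{defn}

For $z\in\R^{I\times2}$ with rows $z^i=(\mu^i,\nu^i)$, let $L_t(z)$ be the maximizer of the strongly concave function
\begin{equation}\label{eq:price}
p\mapsto\sum_i\big(h^i_t(p,\nu^i)+p\mu^i\big).
\end{equation}
Set $\Gamma^i_t(z)=h^i_t(L_t(z),\nu^i)+L_t(z)\mu^i$. The \define{equilibrium system} is
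\begin{equation}\label{eq:system}
dY_t=\Gamma_t(Z_t)\,dt+Z_t\,d\bW_t,\qquad Y_T=\aE.
\end{equation}

\begin{prop}[{cf.\ \cite[Theorem 3.4]{KXZ}}]\label{prop:char}
Under Assumption \ref{ass:eq}, $\ld\in\Lambda(\aE,\af)$ if and only if $\ld=L(Z)$ for some bmo-solution $(Y,Z)$ of \eqref{eq:system}. In that case $Y^i_0$ is the maximal utility of agent $i$ under $\ld$.
\end{prop}

\subsection{Existence}
Our main result removes the condition $\norm{E^i}_{\EBMO,\delta_i}\le M$ from the existence part of \cite[Theorem 3.6]{KXZ}.

\begin{thm}[Existence of equilibrium]\label{thm:main}
Under Assumption \ref{ass:eq}, the system \eqref{eq:system} has a bmo-solution, and $\Lambda(\aE,\af)\neq\emptyset$.
\end{thm}

\begin{rem}
The theorem covers all bounded endowments. By \cite[Proposition A.3]{KXZ}, it also covers all endowments with bounded Malliavin derivative, on any horizon. In particular, the existence statement of \cite[Corollary 3.9]{KXZ} needs neither a large nor a nearly homogeneous population.
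\end{rem}

\subsection{Failure of uniqueness}
The smallness condition cannot be removed from the uniqueness part of \cite[Theorem 3.6]{KXZ}.

\begin{thm}[A continuum of equilibria]\label{thm:many}
Let $I=2$ and $f^1(p,q)=f^2(p,q)=\frac12(p^2+q^2)$. For every $T>0$ there is an endowment vector $\aE$, taking two values in $[-13,13]^2$, for which $\Lambda(\aE,\af)$ contains a continuum of equilibria. No two of these give the agents the same pair of maximal utilities.
\end{thm}

\begin{rem}
In the example, periods of tradable risk alternate with periods of untradable risk, and each period may settle the endowments. In a tradable period, agent 1 sells claims on the event that nothing is settled. If she expects to do better in later periods, the price of these claims falls, and she loses more from the fall than she gains from the better prospect. Going backwards in time, a change in expectations is therefore reversed and amplified, by a factor of about $5/4$ per pair of periods. Changes which vanish as $t\uparrow T$ can thus be visible at time $0$.
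\end{rem}

\subsection{Generic uniqueness}
For $R>0$, let
\[
\Sigma_R=\Big\{y\in\R^I:\ y^i\ge0\text{ for all }i,\ \sum_iy^i\le R\Big\}.
\]
Let $\sX_R$ be the space of $\Sigma_R$-valued $\sF_T$-measurable endowments, with the $\el^2$-distance. It is complete, and its topology is that of convergence in probability. Adding constants to the endowments does not change the equilibria, and moves any bounded $\aE$ into some $\sX_R$.

\begin{thm}[Generic uniqueness and stability]\label{thm:generic}
Let each $f^i$ satisfy Assumption \ref{ass:f}, and let $R>0$. There is a dense $G_\delta$ set $\sG\subseteq\sX_R$ with the following properties.
\begin{enumerate}
\item Each $\aE\in\sG$ has exactly one equilibrium $\ld$. If $\aE_n\to\aE$ in $\sX_R$ and $\ld^n\in\Lambda(\aE_n,\af)$, then $\ld^n\to\ld$ in $H^2$.
\item For all $\aE\in\sX_R$ and $\eps>0$ there is $\aE'\in\sG$ with $\PP[\aE'\ne\aE]<\eps$.
\end{enumerate}
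\end{thm}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:compact}}
We use the measurable Bolzano--Weierstrass lemma of \cite{KS01}: if $(\eta_n)$ is a bounded sequence of $\sF_t$-measurable random vectors, there are $\sF_t$-measurable $\N$-valued variables $\sigma_1<\sigma_2<\cdots$ such that $\eta_{\sigma_n}$ converges a.s. Applied backwards in time, it handles finitely many dates.

\begin{lem}\label{lem:finite}
Let $S\subset\DD$ be finite, and let $\sC_1\supseteq\sC_2\supseteq\cdots$ be nonempty backward-stable subsets of $\sY_S$. Then $\sK=\bigcap_n\overline{\sC_n}$ is nonempty and backward stable. In particular, the closure of a backward-stable subset of $\sY_S$ is backward stable.
\end{lem}

\begin{proof}
Write $S=\{t_1<\dots<t_k\}$. We prove the following statement by induction on $l=0,\dots,k$.
\begin{enumerate}
\item[$(*_l)$] If $y^n\in\sC_n$ and $y^n_{t_j}\to\eta_j$ in probability for every $j>l$, then there is $y\in\sK$ with $y_{t_j}=\eta_j$ for every $j>l$.
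\end{enumerate}
For $l=0$, take $y=\lim y^n$.

Let $l\ge1$. Since the sets $\sC_n$ decrease, we may pass to a subsequence and assume that the convergence is almost sure. Choose $\sF_{t_l}$-measurable indices $\sigma_n\ge n$ such that $y^{\sigma_n}_{t_l}$ converges a.s. Choose integers $k_n\ge n$ with $\PP[\sigma_n>k_n]\le2^{-n}$, and put $\sigma'_n=\sigma_n\wedge k_n$. Almost surely, $\sigma'_n=\sigma_n$ for all large $n$.

The elements $y^n,\dots,y^{k_n}$ lie in $\sC_n$. Finitely many applications of backward stability at time $t_l$ give $\tilde y^n\in\sC_n$ with
\[
\tilde y^n_{t_j}=\sum_{i=n}^{k_n}\one_{\{\sigma'_n=i\}}\,y^i_{t_j},\qquad j\ge l.
\]
Then $\tilde y^n_{t_j}$ converges a.s.\ for every $j\ge l$, and its limit is $\eta_j$ for $j>l$. Applying $(*_{l-1})$ to $(\tilde y^n)$ proves $(*_l)$.

Statement $(*_k)$ shows that $\sK\ne\emptyset$. For stability, let $y,y'\in\sK$ and $A\in\sF_{t_l}$. For each $n$, take elements of $\sC_n$ within distance $1/n$ of $y$ and of $y'$, and paste them along $A$ at time $t_l$, inside $\sC_n$. At each $t_j$ with $j\ge l$, the resulting sequence converges to $\one_Ay_{t_j}+\one_{A^c}y'_{t_j}$. Now $(*_{l-1})$ provides the required element of $\sK$. The last assertion is the case of a constant sequence $(\sC_n)$.
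\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Choose nonempty finite sets $S_1\subset S_2\subset\cdots$ with union $\DD$. Let $p_m$ denote restriction to $S_m$, from any larger set of dates. It is continuous, and it maps backward-stable sets to backward-stable sets.

Call a sequence $(\sK_m)_{m\in\N}$ a \emph{tower} if each $\sK_m$ is a nonempty, closed, backward-stable subset of $\sY_{S_m}$, and $p_m(\sK_{m+1})\subseteq\sK_m$. By Lemma \ref{lem:finite}, the sets
\[
\sK^0_m=\bigcap_n\overline{p_m(\sC_n)},\qquad m\in\N,
\]
form a tower. We order towers by inclusion at every level.

\emph{Step 1: there is a minimal tower below $(\sK^0_m)$.}
Consider a nonempty totally ordered family of towers $(\sK^\alpha_m)_m$, and fix $m$. The space $\sY_{S_m}$ is separable and metrizable, so the intersection of the closed sets $\sK^\alpha_m$ over all $\alpha$ equals the intersection of countably many of them. As the family is totally ordered, these may be taken to form a decreasing sequence. By Lemma \ref{lem:finite}, $\bigcap_\alpha\sK^\alpha_m$ is nonempty, closed and backward stable. These intersections, for $m\in\N$, form a tower below the whole family. Zorn's lemma gives a minimal tower $(\sK_m)$ with $\sK_m\subseteq\sK^0_m$.

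\emph{Step 2: $p_m(\sK_{m+1})$ is dense in $\sK_m$.}
Fix $m$, and set
\[
\sK'_j=\overline{p_j(\sK_{m+1})}\quad\text{for }j\le m,\qquad\sK'_j=\sK_j\quad\text{for }j>m.
\]
By the last assertion of Lemma \ref{lem:finite} and the continuity of restrictions, $(\sK'_j)$ is a tower below $(\sK_j)$. Minimality gives $\sK'_m=\sK_m$.

\emph{Step 3: the limit point.}
By Step 2, we can choose $y^m\in\sK_m$ recursively so that
\[
\norm{y^{m+1}_t-y^m_t}_{\el^1}\le2^{-m},\qquad t\in S_m.
\]
The limits $y_t=\lim_my^m_t$, $t\in\DD$, define $y\in\sY_\DD$. For $m\ge j$ we have $p_j(y^m)\in\sK_j$, and $\sK_j$ is closed. Hence
\[
p_j(y)\in\sK_j\subseteq\overline{p_j(\sC_n)}\qquad\text{for all }j,n.
\]
A basic neighborhood of $y$ involves only finitely many dates, so $y\in\overline{\sC_n}$ for every $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bsde}}
We start with a-priori bounds, obtained by the usual exponential transforms; compare \cite{XZ18}.

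\begin{lem}\label{lem:apriori}
Let $F$ satisfy Assumption \ref{ass:AB}. There are constants $c,C_1>0$ such that every solution of \eqref{eq:bsde} with $Y\in\sinf$ satisfies $|Y|\le C_1$ and $\norm Z_{\bmo}\le C_1$, and such that the processes
\begin{equation}\label{eq:sub}
\Psi^k_t(Y)=\exp(c\,a_k^\top Y_t)+C_1\int_0^t\beta_s^2\,ds,\qquad k=1,\dots,m,
\end{equation}
are submartingales. The constants depend only on $\beta$, $(a_k,\gamma_k,\ell^k)_k$ and an upper bound for $\norm\xi_{\el^\infty}$.
\end{lem}

\begin{proof}
Fix $k$, and set $V=a_k^\top Y$, $\eta=a_k^\top Z$ and $b=\beta\,\one_{\{\eta\ne0\}}\eta/|\eta|$. Since $|b|\le\beta$, (K2) allows us to define $\QQ$ by $d\QQ/d\PP=\EN(b\cdot\bW)_T$. The drift of $V$ under $\QQ$ is
\[
-a_k^\top F(Y,Z)+\beta|\eta|\ge-\ell^k-\tfrac{\gamma_k}2|\eta|^2.
\]
If $\gamma_k>0$, then $\exp(\gamma_k(V+\int_0^\cdot\ell^k_s\,ds))$ is a bounded local $\QQ$-submartingale, and so
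\[
V\le\norm{V_T}_{\el^\infty}+\Big\|\int_0^T\ell^k_s\,ds\Big\|_{\el^\infty}.
\]
If $\gamma_k=0$, then $V+\int_0^\cdot\ell^k_s\,ds$ is a local $\QQ$-submartingale dominated by a $\QQ$-integrable variable. In this case (K2) gives
\[
V\le\norm{V_T}_{\el^\infty}+\norm\beta^2_{\bmo(\QQ)}\le C.
\]
By \eqref{eq:span}, these bounds imply $|Y|\le C$.

Let $c=3+\max_k\gamma_k$. Since $\ell^k+\beta|\eta|\le\frac32\beta^2+\frac12|\eta|^2$, the drift of $e^{cV}$ under $\PP$ is at least
\[
ce^{cV}\big(|\eta|^2-\tfrac32\beta^2\big)\ge C^{-1}|\eta|^2-C\beta^2.
\]
Localization yields $\EE_\tau\int_\tau^T|\eta_t|^2dt\le C$ for every stopping time $\tau$, as well as the submartingale property of \eqref{eq:sub}. As the $a_k$ span $\R^d$, the bound on $Z$ follows.
\end{proof}

The submartingales \eqref{eq:sub} turn convergence at dyadic times into uniform convergence.

\begin{lem}\label{lem:ucp}
Let $(Y^n)$ be a uniformly bounded sequence in $\sinf$ such that all $\Psi^k(Y^n)$ are submartingales. Suppose that $Y^n_t\to Y_t$ in probability for each $t\in\DD$. Then $(Y_t)_{t\in\DD}$ extends to a process $Y\in\sinf$, and $\sup_{t\le T}|Y^n_t-Y_t|\to0$ in probability.
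\end{lem}

\begin{proof}
Each $(\Psi^k_t(Y))_{t\in\DD}$ is a submartingale dominated by an integrable variable. Almost surely, it has one-sided limits along $\DD$ at every point. The same is then true of $Y$, because $Y$ is bounded and the $a_k$ span $\R^d$. Put $\bar Y_t=Y_{t+}$ for $t<T$, and $\bar Y_T=Y_T$.

The filtration satisfies the usual conditions, so $\Psi^k(\bar Y)$ is a c\`adl\`ag submartingale of class (D), and $\Psi^k_t(Y)\le\Psi^k_t(\bar Y)$ for $t\in\DD$. Thus $a_k^\top(Y_t-\bar Y_t)\le0$ for all $k$, and \eqref{eq:span} gives $Y_t=\bar Y_t$ for $t\in\DD$. From now on we write $Y$ for $\bar Y$.

All martingales of a Brownian filtration are continuous. By the Doob--Meyer decomposition, $\Psi^k(Y)$ therefore has no negative jumps on $(0,T]$. Hence, almost surely, $a_k^\top(Y_{t-}-Y_t)\le0$ for all $t$ and $k$. By \eqref{eq:span}, $Y$ is continuous.

Fix $k$, and abbreviate $\Psi^n=\Psi^k(Y^n)$ and $\Psi=\Psi^k(Y)$. For a partition $0=t_0<\dots<t_J=T$ in $\DD$, let
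\[
w=\max_j\sup_{t\in[t_{j-1},t_j]}|\Psi_{t_j}-\Psi_t|,\qquad w_n=w+\sum_j|\Psi^n_{t_j}-\Psi_{t_j}|.
\]
For $t\in[t_{j-1},t_j]$ we have $\Psi^n_t-\Psi_t\le\EE_t[\Psi^n_{t_j}-\Psi_t]\le\EE_t[w_n]$. Doob's maximal inequality gives
\[
\limsup_n\PP\Big[\sup_t(\Psi^n_t-\Psi_t)>\eps\Big]\le\EE[w]/\eps,\qquad\eps>0.
\]
By continuity and dominated convergence, $\EE[w]$ tends to $0$ with the mesh of the partition. Since the processes $Y^n$ are uniformly bounded, it follows that $\sup_t(a_k^\top(Y^n_t-Y_t))_+\to0$ in probability. This holds for each $k$, and \eqref{eq:span} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bsde}]
\emph{Step 1: approximate drivers.}
Let $\rho_n$ be a smooth probability density on $\R^d\times\R^{d\times d'}$, supported in the ball of radius $1/n$ around $0$. With $\chi(x)=(2-x)_+\wedge1$, define
\[
F^n_t(y,z)=\one_{\{\beta_t\le n\}}\,\chi(|z|/n)\,(F_t*\rho_n)(y,z).
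\]
Each $F^n$ is bounded and Lipschitz in $(y,z)$, uniformly in $(\omega,t)$. For fixed $(\omega,t)$, we have $F^n_t\to F_t$ locally uniformly. Since $\beta/n\le1$ wherever $F^n\neq0$,
\begin{align*}
|F^n_t(y,z)|&\le\beta_t^2+2K+2K|z|^2,\\
a_k^\top F^n_t(y,z)&\le\ell^k_t+|a_k|+\gamma_k|a_k|^2+\beta_t|a_k^\top z|+\gamma_k|a_k^\top z|^2.
\end{align*}
We double $K$ and the $\gamma_k$, and add suitable constants to $\beta$ and the $\ell^k$. All $F^n$ then satisfy Assumption \ref{ass:AB} with the same data.

\emph{Step 2: predictable levels of approximation.}
A \emph{level} is a predictable process $N$ taking finitely many values in $\N$. The driver $F^N_t=\sum_n\one_{\{N_t=n\}}F^n_t$ is bounded and Lipschitz, and satisfies Assumption \ref{ass:AB} with the data of Step 1. By \cite{PP90}, on each interval $[t,T]$ the BSDE with driver $F^N$ and terminal value $\xi$ has a unique square-integrable solution. Denote the solution on $[0,T]$ by $(Y^N,Z^N)$. The process $Y^N$ is bounded, because $\xi$ and $F^N$ are. Lemma \ref{lem:apriori} therefore applies, with constants independent of $N$.

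Define $\sY_\DD$ using the ball $\{|y|\le C_1\}$, and set
\[
\sC_n=\big\{(Y^N_t)_{t\in\DD}:\ N\text{ is a level with }N\ge n\big\}.
\]
These sets are nonempty and decreasing. To see that they are backward stable, take levels $N,N'\ge n$, a date $t\in\DD$ and $A\in\sF_t$. Then
\[
N''=n\one_{[0,t]}+(N\one_A+N'\one_{A^c})\one_{(t,T]}
\]
is a level with $N''\ge n$. On $[t,T]$, the pair $\one_A(Y^N,Z^N)+\one_{A^c}(Y^{N'},Z^{N'})$ solves the BSDE with driver $F^{N''}$. By uniqueness, $Y^{N''}=\one_AY^N+\one_{A^c}Y^{N'}$ on $[t,T]$.

\emph{Step 3: passage to the limit.}
By Theorem \ref{thm:compact} and the metrizability of $\sY_\DD$, there are levels $N_n\ge n$ for which $Y^{N_n}_t$ converges in probability at every $t\in\DD$. Write $(\tilde Y^n,\tilde Z^n)=(Y^{N_n},Z^{N_n})$ and $g^n=F^{N_n}(\tilde Y^n,\tilde Z^n)$. By Lemma \ref{lem:ucp} and boundedness, there is $Y\in\sinf$ with $\sup_t|\tilde Y^n_t-Y_t|\to0$ in $\el^2$.

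By Lemma \ref{lem:apriori} and (K1), the variables $\int_0^T|g^n_t|\,dt$ are bounded in $\el^2$. It\^o's formula for $|\tilde Y^n-\tilde Y^j|^2$ gives
\[
\EE\int_0^T|\tilde Z^n_t-\tilde Z^j_t|^2dt\le2\,\EE\Big[\sup_t|\tilde Y^n_t-\tilde Y^j_t|\int_0^T\big(|g^n_t|+|g^j_t|\big)dt\Big],
\]
and the right-hand side tends to $0$ as $n,j\to\infty$. Thus $\tilde Z^n\to Z$ in $H^2$ for some $Z$, and $\norm Z_{\bmo}\le C_1$.

Along a subsequence, $(\tilde Y^n,\tilde Z^n)\to(Y,Z)$ almost everywhere. Since $N_n\ge n$, Step 1 shows that $g^n\to F(Y,Z)$ almost everywhere along this subsequence. The sequence $\beta^2+K|\tilde Z^n|^2$ dominates $|g^n|$ and is uniformly integrable on $[0,T]\times\Omega$. So $g^n\to F(Y,Z)$ in $\el^1(dt\otimes d\PP)$ as well. All terms in the equation for $(\tilde Y^n,\tilde Z^n)$ converge, and $(Y,Z)$ solves \eqref{eq:bsde}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:h}}
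Since $\partial_{22}f\ge\delta$, the equation $\partial_2f(p,q)=\nu$ has a unique solution $q=q(p,\nu)$. It attains the supremum, vanishes at the origin, and is $C^1$ by the implicit function theorem. Differentiating $h=q\nu-f(p,q)$ gives $\partial_1h=-\partial_1f(p,q)$ and $\partial_2h=q$, which is (2). A second differentiation gives
\[
\partial_{11}h=-\frac{\det D^2f}{\partial_{22}f},\qquad
\partial_{12}h=-\frac{\partial_{12}f}{\partial_{22}f},\qquad
\partial_{22}h=\frac1{\partial_{22}f}.
\]
As $\partial_{22}f$ lies between the two eigenvalues of $D^2f$, we obtain (1). Finally, (3) follows from $\frac\delta2(p^2+q^2)\le f(p,q)\le\frac\Delta2(p^2+q^2)$. \qed

\subsection{Proof of Proposition \ref{prop:single}}
\emph{Existence.} Take $(X,\zeta)$ from \eqref{eq:X}. Put $g_t(\mu,\nu)=h_t(\ld_t,\nu)+\ld_t\mu$ and $F_t(z)=\frac1{2\delta}|\zeta_t|^2-g_t(z+\zeta_t)$. By Lemma \ref{lem:h}(3),
\[
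-\tfrac1\delta|\zeta||z|-\tfrac1{2\delta}|z|^2\le F(z)\le\tfrac1{2\delta}|\zeta|^2+\tfrac\Delta2\ld^2+|\ld||\zeta|+|\ld||z|.
\]
Thus Assumption \ref{ass:AB} holds with $d=1$, $a_1=-1$, $a_2=1$, $\ell^1=0$, $\gamma_2=0$ and $\beta=C(|\ld|+|\zeta|)$. Apply Theorem \ref{thm:bsde} with $\xi=0$. Adding $(X,\zeta)$ to the resulting solution gives a bmo-solution of \eqref{eq:single}.

\emph{Optimality.} By (K1) and H\"older's inequality, every process in $\bmo$ is square integrable under $dt\otimes d\QQ$, for every $\QQ\in\sQ$. In particular, as $\hat\pi\in\bmo$, the process $\hat\pi\cdot B^\ld$ is a martingale under every $\QQ\in\sM^\ld$.

Let $\hat\theta=(\ld,\partial_2h(\ld,\nu))\in\bmo$, and let $\hQ\in\sM^\ld$ be the measure with $\theta(\hQ)=\hat\theta$. By Lemma \ref{lem:h}(2), $Df(\hat\theta)=(\mu+\hat\pi,\nu)$, and $V=Y+\hat\pi\cdot B^\ld$ satisfies
\[
dV_t=\big(\langle Df_t(\hat\theta_t),\hat\theta_t\rangle-f_t(\hat\theta_t)\big)dt+Df_t(\hat\theta_t)\,d\bW_t.
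\]
For $\QQ\in\sQ$ and $\theta=\theta(\QQ)$, Girsanov's theorem gives
\[
\EE^\QQ\Big[V_T+\int_0^Tf_t(\theta_t)dt\Big]=Y_0+\EE^\QQ\int_0^T\Big(f_t(\theta_t)-f_t(\hat\theta_t)-\langle Df_t(\hat\theta_t),\theta_t-\hat\theta_t\rangle\Big)dt.
\]
The last integrand lies between $0$ and $\frac\Delta2|\theta-\hat\theta|^2$. Hence $U(V_T)=Y_0$.

Now let $\pi\in\sA^\ld$. The process $G=(\pi-\hat\pi)\cdot B^\ld$ is a $\hQ$-supermartingale. If $\QQ\sim\hQ$ and $d\QQ/d\hQ$ is bounded, then $\QQ\in\sQ$, and the last display implies
\begin{equation}\label{eq:dual}
U(E+\pi\cdot B^\ld_T)=U(V_T+G_T)\le Y_0+\EE^\QQ[G_T]+\Delta H(\QQ|\hQ).
\end{equation}
The choice $\QQ=\hQ$ shows that $\hat\pi$ is optimal.

\emph{Uniqueness of the strategy.} If $\pi$ is optimal too, the same choice gives $\EE^{\hQ}[G_T]=0$, so $G$ is a $\hQ$-martingale. Take a bounded $\eta$ with $\EE^{\hQ}[\eta]=0$, and use $d\QQ/d\hQ=1+\eps\eta$ in \eqref{eq:dual}. Since $x\log x\le x(x-1)$, we get
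\[
0\le\eps\,\EE^{\hQ}[\eta G_T]+\Delta\eps^2\,\EE^{\hQ}[\eta^2]
\]
for all small $\eps$ of either sign. Therefore $\EE^{\hQ}[\eta G_T]=0$ for every such $\eta$, and $G_T=0$. It follows that $G=0$ and $\pi=\hat\pi$. \qed

\subsection{Proof of Proposition \ref{prop:char}}
The number $L_t(z)$ is the unique root $p$ of
\begin{equation}\label{eq:clear}
\sum_i\big(\partial_1h^i_t(p,\nu^i)+\mu^i\big)=0.
\end{equation}
The left-hand side is predictable, uniformly Lipschitz in $z$, and zero at $(p,z)=0$. Its derivative in $p$ is at most $-\sum_i\delta_i$. Hence $L$ is predictable and
\begin{equation}\label{eq:Llip}
L_t(0)=0,\qquad|L_t(z)-L_t(z')|\le C|z-z'|.
\end{equation}

If $(Y,Z)$ is a bmo-solution of \eqref{eq:system}, then $\ld=L(Z)\in\bmo$, and $(Y^i,Z^i)$ solves \eqref{eq:single} for agent $i$. By Proposition \ref{prop:single}, $Y^i_0$ is that agent's maximal utility, and \eqref{eq:clear} says that the optimal strategies add up to zero.

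Conversely, let $\ld$ be an equilibrium, and take a bmo-solution $(Y^i,Z^i)$ of \eqref{eq:single} for each agent. Since optimal strategies are unique, market clearing means that $p=\ld$ solves \eqref{eq:clear} with $z=Z$. So $\ld=L(Z)$, and $(Y,Z)$ solves \eqref{eq:system}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{eq:Llip} and Lemma \ref{lem:h}(1), there is a constant $K_0>0$ such that
\begin{equation}\label{eq:Glip}
\Gamma_t(0)=0,\qquad|\Gamma_t(z+z')-\Gamma_t(z)|\le K_0(|z|+|z'|)\,|z'|.
\end{equation}
We also have the two one-sided bounds behind the a-priori estimate \cite[Lemma 4.3]{KXZ}:
\begin{equation}\label{eq:signs}
\Gamma^i_t(z)\le\tfrac1{2\delta_i}|z^i|^2,\qquad\sum_i\Gamma^i_t(z)\ge\sum_ih^i_t(0,\nu^i)\ge0.
\end{equation}
They follow from Lemma \ref{lem:h}(3) and the fact that $L_t(z)$ maximizes \eqref{eq:price}.

Let $(X^i,\zeta^i)$ satisfy \eqref{eq:X} for $E^i$ and $\delta_i$, and let $\zeta$ be the matrix with rows $\zeta^i$. Define
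\[
F^i_t(z)=\tfrac1{2\delta_i}|\zeta^i_t|^2-\Gamma^i_t(z+\zeta_t).
\]
By \eqref{eq:Glip} and \eqref{eq:signs}, we have $|F(z)|\le C(|\zeta|^2+|z|^2)$ and
\[
-F^i(z)\le\tfrac1{\delta_i}|\zeta^i||z^i|+\tfrac1{2\delta_i}|z^i|^2,\qquad\sum_iF^i(z)\le\sum_i\tfrac1{2\delta_i}|\zeta^i|^2.
\]
Let $a_1,\dots,a_I$ be the negatives of the coordinate vectors, and let $a_{I+1}=(1,\dots,1)$. These vectors positively span $\R^I$. Assumption \ref{ass:AB} holds with $\beta=C|\zeta|$ and
\[
\gamma_i=1/\delta_i,\quad\ell^i=0\quad(i\le I),\qquad\gamma_{I+1}=0,\quad\ell^{I+1}=\sum_i\tfrac1{2\delta_i}|\zeta^i|^2.
\]
Theorem \ref{thm:bsde} gives a solution $(\tilde Y,\tilde Z)\in\sinf\times\bmo$ of \eqref{eq:bsde} with $\xi=0$. Then $(X+\tilde Y,\zeta+\tilde Z)$ is a bmo-solution of \eqref{eq:system}. By Proposition \ref{prop:char}, $L(\zeta+\tilde Z)$ is an equilibrium. \qed

\begin{rem}\label{rem:bdd}
The case $\zeta=0$ shows that $-\Gamma$ itself satisfies Assumption \ref{ass:AB}. By Lemma \ref{lem:apriori}, every solution of \eqref{eq:system} with $Y\in\sinf$ is a bmo-solution, and $\norm Z_{\bmo}$ is bounded in terms of $\af$ and an upper bound for $\norm\aE_{\el^\infty}$.
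\end{rem}

\subsection{Proof of Theorem \ref{thm:many}}
We concatenate explicit solutions, and exploit an expanding eigenvalue of the map which solves one block backwards. A strategy of this type, with an infinite-dimensional bifurcation argument, is used in \cite{Wang26} for the system considered there. Here, alternating between $B$ and $W$ produces an explicit map of the plane.

\emph{Step 1: two kinds of explicit solutions.}
We have $h^i(p,\nu)=\frac12(\nu^2-p^2)$, so \eqref{eq:system} becomes
\begin{equation}\label{eq:exp}
dY^i_t=\big(\tfrac12(\nu^i_t)^2-\tfrac12\ld_t^2+\ld_t\mu^i_t\big)dt+\mu^i_t\,dB_t+\nu^i_t\,dW_t,\qquad\ld=\tfrac12(\mu^1+\mu^2).
\end{equation}
For $y\in\R^2$, write $\bar y=\frac12(y^1+y^2)$ and $\check y=\frac12(y^1-y^2)$. The maps
\[
\vp_W(y)=\big(e^{-y^1},e^{-y^2}\big),\qquad\vp_B(y)=\big(e^{-\bar y},\check y\,e^{-\bar y}\big)
\]
are diffeomorphisms of $\R^2$ onto the convex sets $(0,\infty)^2$ and $(0,\infty)\times\R$, respectively.

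Suppose that, on some interval, $\vp_W(Y)$ is a martingale driven by $W$ alone. Then $\mu^1=\mu^2=\ld=0$, and by It\^o's formula the drift of $Y^i$ is $\frac12(\nu^i)^2$. So \eqref{eq:exp} holds on that interval.

Suppose instead that $\vp_B(Y)$ is a martingale driven by $B$ alone. Then $\nu^1=\nu^2=0$. The martingale property of $e^{-\bar Y}$ forces the drift of $\bar Y$ to be $\frac12\ld^2$. That of $\check Ye^{-\bar Y}$ forces the drift of $\check Y$ to be $\ld\check\mu$. The drifts of $Y^1$ and $Y^2$ are therefore
\[
\tfrac12\ld^2\pm\ld\check\mu=-\tfrac12\ld^2+\ld(\ld\pm\check\mu).
\]
Since $\mu^1=\ld+\check\mu$ and $\mu^2=\ld-\check\mu$, \eqref{eq:exp} holds again.

\emph{Step 2: a map with a saddle point.}
Let $v=(12,-12)$, $b=(-12,12)$ and $r=\frac12e^{-12}$. Define $w\in\R^2$ by
\[
(1-r)\vp_W(w)=(e^{-12}-r,\ e^{12}-r).
\]
Then $|w^i|\le12+\log2<13$. Define smooth maps of $\R^2$ by
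\begin{align*}
\Phi_W(y)&=\vp_W^{-1}\big(r\vp_W(y)+(1-r)\vp_W(w)\big),\\
\Phi_B(y)&=\vp_B^{-1}\big(\tfrac12\vp_B(y)+\tfrac12\vp_B(b)\big),
\end{align*}
and let $\Phi=\Phi_B\circ\Phi_W$. The choice of $w$ gives
\[
\Phi_W(0)=v,\qquad D\Phi_W(0)=\operatorname{diag}(re^{12},re^{-12})=\tfrac12\operatorname{diag}(1,e^{-24}).
\]
The point $x=\Phi_B(y)$ is determined by
\[
e^{-\bar x}=\frac{e^{-\bar y}+1}2,\qquad\check x=\frac{\check y\,e^{-\bar y}-12}{e^{-\bar y}+1}.
\]
At $y=v$ we have $(\bar y,\check y)=(0,12)$. There $x=0$, $d\bar x=\frac12d\bar y$ and $d\check x=\frac12d\check y-6\,d\bar y$. In the original coordinates, we obtain $\Phi(0)=0$ and
\[
D\Phi_B(v)=\frac12\begin{pmatrix}-5&-6\\6&7\end{pmatrix},\qquad
D\Phi(0)=\frac14\begin{pmatrix}-5&-6e^{-24}\\6&7e^{-24}\end{pmatrix}.
\]
The characteristic polynomial of $D\Phi(0)$ equals $\frac1{16}e^{-24}>0$ at $0$, and $-\frac14+\frac{29}{16}e^{-24}<0$ at $-1$. So one eigenvalue lies in $(-1,0)$ and the other in $(-\infty,-1)$.

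Thus $\Phi$ is a diffeomorphism near $0$, with a hyperbolic saddle there. By the unstable manifold theorem \cite[Section 6.2]{KH95}, there is a smooth arc through $0$ on which all iterates of the local inverse of $\Phi$ are defined and converge to $0$. For each $y_0$ in this arc we obtain a bounded sequence $(y_n)$ with
\[
y_n=\Phi(y_{n+1}),\qquad n\ge0.
\]

\emph{Step 3: the endowments.}
Let $t_j=T(1-2^{-j})$ for $j\ge0$. For even $j$, choose an event $A_j$ of probability $\frac12$ determined by $B_{t_{j+1}}-B_{t_j}$, and set $(\vp_j,e_j)=(\vp_B,b)$. For odd $j$, choose an event $A_j$ of probability $r$ determined by $W_{t_{j+1}}-W_{t_j}$, and set $(\vp_j,e_j)=(\vp_W,w)$.

Let $J$ be the first $j$ for which $A_j$ does not occur. The events are independent, so $J<\infty$ a.s. Also, $\{J\ge j\}\in\sF_{t_j}$. Put
\[
\aE=e_J\in\{b,w\}.
\]
This vector does not depend on $y_0$.

\emph{Step 4: the equilibria.}
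Fix $y_0$ in the arc, and set $x_{2n}=y_n$ and $x_{2n+1}=\Phi_W(y_{n+1})$. The sequence $(x_j)$ is bounded, and
\begin{equation}\label{eq:rec}
\vp_j(x_j)=\PP[A_j]\,\vp_j(x_{j+1})+(1-\PP[A_j])\,\vp_j(e_j),\qquad j\ge0.
\end{equation}
For $t\in[t_j,t_{j+1}]$, let $P^j_t=\PP[A_j|\sF_t]$ and
\[
Y_t=\begin{cases}
\vp_j^{-1}\big(P^j_t\,\vp_j(x_{j+1})+(1-P^j_t)\,\vp_j(e_j)\big)&\text{on }\{J\ge j\},\\
e_J&\text{on }\{J<j\}.
\end{cases}
\]
On $\{J\ge j\}$, this process starts at $x_j$, by \eqref{eq:rec}. It ends at $x_{j+1}$ if $A_j$ occurs, and at $e_j$ otherwise. The pieces therefore fit together. With $Y_T=\aE$, they form a continuous adapted process which starts at $y_0$ and equals $\aE$ on $[t_{J+1},T]$. It is bounded, because the arguments of $\vp_B^{-1}$ and $\vp_W^{-1}$ stay in compact subsets of their convex domains.

The martingale $P^j$ is driven by $B$ for even $j$, and by $W$ for odd $j$. By Step 1, $Y$ satisfies \eqref{eq:exp} on each $[t_j,t_{j+1}]$. Its integrand $Z$ vanishes after $t_{J+1}<T$, so $Z\in\sP^2$ and \eqref{eq:exp} holds on $[0,T]$. By Remark \ref{rem:bdd}, $Z\in\bmo$.

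Proposition \ref{prop:char} now shows that $\ld=L(Z)$ is an equilibrium, under which the pair of maximal utilities is $y_0$. These utilities are determined by $\ld$ and $\aE$, so different points of the arc give different equilibria. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
As in \cite{Wang26}, we find a dense set of endowments at which all solutions are stable, and then pass to a $G_\delta$ set. Our dense set is obtained by stopping the solutions given by Theorem \ref{thm:main}.

\begin{lem}\label{lem:local}
There is a constant $C_0=C_0(\af,R)>0$ with the following property. If $(Y,Z)$ is a bmo-solution of \eqref{eq:system} with $\aE\in\sX_R$, then $Y$ takes values in $\Sigma_R$, $\norm Z_{\bmo}\le C_0$, and
\begin{equation}\label{eq:local}
|Y_\rho-x|^2\le C_0\,\EE_\rho\big[|Y_\tau-x|^2\big]
\end{equation}
for all stopping times $\rho\le\tau$ and all $\sF_\rho$-measurable $\Sigma_R$-valued $x$.
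\end{lem}

\begin{proof}
By \eqref{eq:signs}, $\sum_iY^i$ is a submartingale, so $\sum_iY^i\le R$. By \eqref{eq:signs} and (K2), $Y^i$ is a supermartingale under the measure with density $\EN(-\frac1{2\delta_i}Z^i\cdot\bW)_T$, so $Y^i\ge0$. The bound on $Z$ now follows from Remark \ref{rem:bdd}.

Again by \eqref{eq:signs}, each $e^{-Y^i/\delta_i}$ is a bounded submartingale. Hence the function
\[
\psi(y)=\sum_i\big(\delta_ie^{-y^i/\delta_i}-\delta_i+y^i\big)
\]
satisfies $\psi(Y_\rho-x)\le\EE_\rho[\psi(Y_\tau-x)]$. On $[-R,R]^I$, it lies between two positive multiples of $|y|^2$. This gives \eqref{eq:local}.
\end{proof}

With $K_0$ as in \eqref{eq:Glip}, put $\kappa=1/(4K_0)$ and $\eps_0=\kappa/(4\sqrt{C_0})$. Call a bmo-solution $(Y,Z)$ \define{tame} if $\int_0^T|Z_t|^2dt\in\el^\infty$ and there are finitely many stopping times $0=\tau_0\le\dots\le\tau_k=T$ such that $|Y-Y_{\tau_{j-1}}|\le\eps_0$ on each $[\tau_{j-1},\tau_j]$.

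\begin{lem}\label{lem:tame}
Suppose that $\aE\in\sX_R$ has a tame solution $(Y,Z)$. If $\aE_n\to\aE$ in $\sX_R$, and $(Y^n,Z^n)$ is any bmo-solution with terminal value $\aE_n$, then $Z^n\to Z$ in $H^2$.
\end{lem}

\begin{proof}
Write $y^n=Y^n-Y$ and $z^n=Z^n-Z$, and let $[\sigma,\tau]=[\tau_{j-1},\tau_j]$. By backward induction on $j$, it is enough to show that $\EE|y^n_\tau|^2\to0$ implies
\begin{equation}\label{eq:step}
\EE|y^n_\sigma|^2+\tfrac14\,\EE\int_\sigma^\tau|z^n_t|^2dt\to0.
\end{equation}

Apply \eqref{eq:local} to $Y^n$, with $\rho=(t\vee\sigma)\wedge\tau$ and $x=Y_\rho$. As $|Y_\tau-Y_\rho|\le2\eps_0$, we get
\[
|y^n_\rho|^2\le2C_0\,\EE_\rho|y^n_\tau|^2+8C_0\eps_0^2=2C_0\,\EE_\rho|y^n_\tau|^2+\tfrac12\kappa^2.
\]
By continuity, this holds for all $t$ simultaneously. Doob's inequality then shows that the events $G_n=\{\sup_{[\sigma,\tau]}|y^n|>\kappa\}$ satisfy $\PP[G_n]\to0$.

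By \eqref{eq:Glip}, the drift of $|y^n|^2$ on $[\sigma,\tau]$ is at least
\[
|z^n|^2-2K_0|y^n||Z||z^n|-2K_0|y^n||z^n|^2
\ge\tfrac14|z^n|^2-4K_0^2|Z|^2|y^n|^2-C\one_{G_n}|z^n|^2.
\]
Here we used Young's inequality, the uniform bound on $y^n$, and the fact that $2K_0|y^n|\le\frac12$ outside $G_n$.

The process $\exp(4K_0^2\int_0^\cdot|Z_t|^2dt)$ is bounded and at least $1$. It\^o's formula for its product with $|y^n|^2$ shows that the left-hand side of \eqref{eq:step} is at most
\[
C\,\EE|y^n_\tau|^2+C\,\EE\Big[\one_{G_n}\int_0^T|z^n_t|^2dt\Big],
\]
with $C$ independent of $n$. By Lemma \ref{lem:local}, (K1) and the Cauchy--Schwarz inequality, the last term is at most $C\,\PP[G_n]^{1/2}$. This proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For $m\in\N$, let $O_m$ be the union of all open sets $O\subseteq\sX_R$ for which $\bigcup_{\aE\in O}\Lambda(\aE,\af)$ has diameter at most $1/m$ in $H^2$. Then $\sG=\bigcap_mO_m$ is a $G_\delta$ set. Property (1) follows from this definition and Theorem \ref{thm:main}. By Lemma \ref{lem:tame}, Proposition \ref{prop:char} and \eqref{eq:Llip}, the set $\sG$ contains every $\aE\in\sX_R$ which has a tame solution.

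It remains to prove (2), which implies density. Given $\aE\in\sX_R$, take a bmo-solution $(Y,Z)$ from Theorem \ref{thm:main}. Set $\tau_0=0$ and
\[
\tau_j=\inf\Big\{t\ge\tau_{j-1}:\ |Y_t-Y_{\tau_{j-1}}|\ge\eps_0\ \text{ or }\int_{\tau_{j-1}}^t|Z_s|^2ds\ge1\Big\}\wedge T.
\]
Since $Y$ is continuous and $Z\in\sP^2$, there is $k$ with $\PP[\tau_k<T]<\eps$. Let $\aE'=Y_{\tau_k}$, which lies in $\sX_R$ by Lemma \ref{lem:local}. Because $\Gamma(0)=0$, the stopped pair $(Y_{\cdot\wedge\tau_k},Z\one_{[0,\tau_k]})$ is a solution with terminal value $\aE'$. It is tame, with the stopping times $\tau_0,\dots,\tau_k,T$. Hence $\aE'\in\sG$ and $\PP[\aE'\neq\aE]<\eps$.
\end{proof}

\begin{thebibliography}{KXZ22}

\bibitem[BR14]{BR14}
N.~Bouchemella and P.~Raynaud de Fitte, \emph{Weak solutions of backward stochastic differential equations with continuous generator}, Stochastic Process. Appl. \textbf{124} (2014); arXiv:1104.1192.

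\bibitem[CL15]{CL15}
J.~H. Choi and K.~Larsen, \emph{Taylor approximation of incomplete Radner equilibrium models}, Finance Stoch. \textbf{19} (2015); arXiv:1310.2973.

\bibitem[ESX22]{ESX22}
L.~Escauriaza, D.~C. Schwarz and H.~Xing, \emph{Radner equilibrium and systems of quadratic BSDEs with discontinuous generators}, Ann. Appl. Probab. \textbf{32} (2022); arXiv:2008.03500.

\bibitem[FHT25]{FHT25}
S.~Fan, Y.~Hu and S.~Tang, \emph{Multi-dimensional non-Markovian backward stochastic differential equations of interactively quadratic generators}, Electron. J. Probab. (2025); arXiv:2410.08748.

\bibitem[FHT26]{FHT26}
S.~Fan, Y.~Hu and S.~Tang, \emph{Systems of quadratic BSDEs with unbounded terminal data}, preprint, 2026, arXiv:2611.29271.

\bibitem[FdR11]{FdR11}
C.~Frei and G.~dos Reis, \emph{A financial market with interacting investors: does an equilibrium exist?}, Math. Financ. Econ. \textbf{4} (2011), 161--182.

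\bibitem[HR19]{HR19}
J.~Harter and A.~Richou, \emph{A stability approach for solving multidimensional quadratic BSDEs}, Electron. J. Probab. \textbf{24} (2019); arXiv:1606.08627.

\bibitem[HSZ26]{HSZ26}
U.~Horst, E.~Schmidek and H.~Zhang, \emph{Multidimensional quadratic BSDEs with weak interactions and their applications in mean-field games of controls}, preprint, 2026, arXiv:2606.27640.

\bibitem[HT16]{HT16}
Y.~Hu and S.~Tang, \emph{Multi-dimensional backward stochastic differential equations of diagonally quadratic generators}, Stochastic Process. Appl. \textbf{126} (2016), 1066--1086.

\bibitem[Jac23]{Jac23}
J.~Jackson, \emph{The reverse H\"older inequality for matrix-valued stochastic exponentials and applications to quadratic BSDE systems}, Stochastic Process. Appl. \textbf{160} (2023).

\bibitem[J\v Z22]{JZ22}
J.~Jackson and G.~\v Zitkovi\'c, \emph{Existence and uniqueness for non-Markovian triangular quadratic BSDEs}, SIAM J. Control Optim. \textbf{60} (2022); arXiv:2101.12302.

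\bibitem[KS01]{KS01}
Yu.~Kabanov and Ch.~Stricker, \emph{A teachers' note on no-arbitrage criteria}, S\'eminaire de Probabilit\'es XXXV, Lecture Notes in Math., vol.~1755, Springer, 2001, pp.~149--152.

\bibitem[KX\v Z15]{KXZ}
C.~Kardaras, H.~Xing and G.~\v Zitkovi\'c, \emph{Incomplete stochastic equilibria for dynamic monetary utility}, preprint, arXiv:1505.07224.

\bibitem[KX\v Z22]{KXZ22}
C.~Kardaras, H.~Xing and G.~\v Zitkovi\'c, \emph{Incomplete stochastic equilibria with exponential utilities close to Pareto optimality}, Stochastic Analysis, Filtering, and Stochastic Optimization, Springer, 2022.

\bibitem[KH95]{KH95}
A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Kaz94]{Kaz94}
N.~Kazamaki, \emph{Continuous exponential martingales and BMO}, Lecture Notes in Math., vol.~1579, Springer, 1994.

\bibitem[PP90]{PP90}
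\'E.~Pardoux and S.~Peng, \emph{Adapted solution of a backward stochastic differential equation}, Systems Control Lett. \textbf{14} (1990), 55--61.

\bibitem[Tev08]{Tev08}
R.~Tevzadze, \emph{Solvability of backward stochastic differential equations with quadratic growth}, Stochastic Process. Appl. \textbf{118} (2008), 503--515.

\bibitem[Wan26]{Wang26}
S.~Wang, \emph{Universal existence and generic uniqueness for quadratic BSDE systems in a two-player stochastic differential game}, preprint, 2026, arXiv:2609.29762.

\bibitem[Wes22]{Wes}
K.~Weston, \emph{Existence of an equilibrium with limited participation}, arXiv:2206.12399.

\bibitem[W\v Z20]{WZ20}
K.~Weston and G.~\v Zitkovi\'c, \emph{An incomplete equilibrium with a stochastic annuity}, Finance Stoch. \textbf{24} (2020); arXiv:1809.05947.

\bibitem[X\v Z18]{XZ18}
H.~Xing and G.~\v Zitkovi\'c, \emph{A class of globally solvable Markovian quadratic BSDE systems and applications}, Ann. Probab. \textbf{46} (2018), 491--550.

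\bibitem[\v Zit12]{Zit12}
G.~\v Zitkovi\'c, \emph{An example of a stochastic equilibrium with incomplete markets}, Finance Stoch. \textbf{16} (2012), 177--206.

\end{thebibliography}

\end{document}
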